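\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}[Def]{Remark}
\newtheorem*{Conv}{Conventions}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{MThm1}{Main Theorem 1}
\newtheorem*{MThm2}{Main Theorem 2}

\def\mcS{\mathcal{S}}
\def\mfa{\mathfrak{a}}
\def\mfb{\mathfrak{b}}
\def\mfc{\mathfrak{c}}
\def\mfg{\mathfrak{g}}
\def\mfm{\mathfrak{m}}
\def\mfn{\mathfrak{n}}
\def\mfp{\mathfrak{p}}
\def\mfq{\mathfrak{q}}
\def\mfs{\mathfrak{s}}
\def\mft{\mathfrak{t}}
\DeclareMathOperator{\fgmod}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ASpec}{ASpec}
\DeclareMathOperator{\ASupp}{ASupp}
\DeclareMathOperator{\Kdim}{Kdim}
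\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\sr}{sr}

\title{Serre's problem for enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated projective module of rank at least two over the enveloping algebra of a finite-dimensional Lie algebra in characteristic zero is free. This follows from a stable range theorem for right noetherian algebras over an infinite field, which we obtain by specializing polynomial families. We also show that a simple noetherian ring of finite global dimension with infinite center is Morita equivalent to a domain.
\end{abstract}

\maketitle

\section{Introduction}

Freeness of projective modules has been studied for many noncommutative analogues of polynomial rings (see \cite[Chapter VIII]{Lam} and \cite[Chapter 11]{MR}). The model for this work is the solution of Serre's problem.

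\begin{Thm}[Quillen \cite{Quillen76}, Suslin \cite{Suslin76}]
Every finitely generated projective module over a polynomial ring in finitely many variables over a field is free.
\end{Thm}

A polynomial ring is the enveloping algebra of an abelian Lie algebra. For an arbitrary finite-dimensional Lie algebra $\mfg$, Quillen \cite{Quillen73} showed that the finitely generated projective $U(\mfg)$-modules are stably free. Stafford \cite{Stafford85} showed that $U(\mfg)$ has a non-free projective right ideal whenever $\mfg$ is not abelian. What remains of Serre's problem for $U(\mfg)$ is therefore the question whether the projective modules of rank at least two are free.

The corresponding question has an affirmative answer for the Weyl algebras in characteristic zero \cite{StaffordWeyl} and for polynomial rings over division rings with infinite center (\cite{Suslin78}, \cite{Stafford80}). For $U(\mfg)$, the best general result known to us is that a projective module is free if its rank exceeds the Krull dimension of $U(\mfg)$ (\cite{Stafford81}, \cite[Chapter 11]{MR}). This bound grows with $\mfg$.

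The aim of this paper is to settle the question in characteristic zero. We write $\sr R$ for the stable rank of a ring $R$.

\begin{MThm1}[Theorem \ref{Thm:enveloping}]
Let $\mfg$ be a finite-dimensional Lie algebra over a field of characteristic zero.
\begin{enumerate}
\item Every finitely generated projective $U(\mfg)$-module of rank at least two is free.
\item For $m\geq 3$, the elementary group $E_m(U(\mfg))$ acts transitively on the unimodular rows of length $m$.
\item $\sr U(\mfg)\leq\max\{2,\,1+\dim\mfg/[\mfg,\mfg]\}$.
\end{enumerate}
\end{MThm1}

By Stafford's examples, the bound in (1) is the best possible for every non-abelian $\mfg$. We do not decide the question in positive characteristic.

The difficulty is that $U(\mfg)$ has many prime ideals, and its prime factor rings range from commutative rings and matrix algebras to simple domains. Our second main result handles them uniformly. Let $\mfp$ be a prime ideal of a right noetherian ring $R$, and let $Q_\mfp$ be the right quotient ring of $R/\mfp$. Define $\deg\mfp\in\{1,2,\ldots,\infty\}$ to be the square root of the dimension of $Q_\mfp$ over its center. For a finitely generated module $M$, set
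\[
\rho_\mfp(M)=\operatorname{length}(M\otimes_RQ_\mfp)/\operatorname{length}(Q_\mfp).
\]

\begin{MThm2}[Theorem \ref{Thm:stable}]
Let $R$ be a right noetherian algebra over an infinite field with $\Kdim R\leq d<\infty$, and let $\mfa$ be an ideal of $R$. Let $M$ be a module generated by $a_1,\ldots,a_m,c$ such that $M=\sum_ia_iR+M\mfa$. Assume that
\[
m>\rho_\mfp(M)\quad\text{and}\quad(m-\rho_\mfp(M))\deg\mfp\geq d
\]
for every prime ideal $\mfp$ not containing $\mfa$. Then there exist $y_1,\ldots,y_m\in\mfa$ such that $a_1+cy_1,\ldots,a_m+cy_m$ generate $M$.
\end{MThm2}

Theorems of this type go back to Bass \cite{Bass} and Eisenbud and Evans \cite{EE}, and to Stafford \cite{Stafford81} for noncommutative noetherian rings. The new feature is the factor $\deg\mfp$. For $U(\mfg)$, it reduces the problem to the representations of small dimension, and these factor through a polynomial ring over a semisimple algebra.

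We first construct the $y_i$ as polynomials in central variables, and then specialize the variables. To follow what survives a specialization, we use the classical relative Krull dimension, which we describe in terms of monoform modules and the atom spectrum by means of Kanda's classification of Serre subcategories \cite{Kanda}. The construction of the polynomials uses Cohn's specialization lemma \cite{Cohn}. It also uses decreasing chains of annihilators, as in \cite{Stafford76}, and monomials of distinct degrees, in the spirit of \cite{StaffordWeyl}.

A simpler form of the argument applies to another question. A simple noetherian ring need not be Morita equivalent to a domain \cite{StaffordMorita}, and it has been asked whether finite global dimension is sufficient. This is known if the global dimension is at most two (Faith and Michler; see \cite{CF}), or if the Krull dimension is one \cite{Stafford79}. Theorem \ref{Thm:simple} gives an affirmative answer whenever the center is infinite, with no assumption on the Krull dimension. The case of a finite center is not settled here.

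\begin{Conv}
We denote by $k$ an infinite field. Modules are right modules, and $\fgmod R$ is the category of finitely generated ones. Variables in polynomial rings are central, and $M[t]=M\otimes_kk[t]$. We write $\Kdim$ for the right Krull dimension of Gabriel and Rentschler. If $R$ is right noetherian of finite Krull dimension, then $\Kdim R[t_1,\ldots,t_j]=\Kdim R+j$ (\cite[6.5.4]{MR}).

A row $(v_1,\ldots,v_m)$ is \emph{unimodular} if $\sum_iv_iR=R$. The group $E_m(R)$ generated by the elementary matrices $e_{ij}(b)$ acts on rows from the right, and $e_1=(1,0,\ldots,0)$. If a row remains unimodular after one entry is deleted, then it belongs to $e_1E_m(R)$. The stable rank $\sr R$ is the least $m\geq1$ such that, for every unimodular row $(a_1,\ldots,a_m,c)$, some row $(a_1+cy_1,\ldots,a_m+cy_m)$ is unimodular.
\end{Conv}

\section{Atom spectrum and specialization}
\label{sec:atom}

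In this section, $B$ is a right noetherian $k$-algebra, and all $B$-modules are finitely generated. A \emph{proper quotient} is a quotient by a nonzero submodule. We begin with the notions from \cite{Kanda} that we need.

\begin{Def}
A nonzero module $H$ is \emph{monoform} if no nonzero submodule of $H$ embeds in a proper quotient of $H$. Two monoform modules are equivalent if they have isomorphic nonzero submodules. The class of $H$ is its \emph{atom} $\overline H$, and $\ASpec B$ is the set of atoms. The \emph{atom support} $\ASupp M$ consists of the atoms of the monoform subquotients of $M$. The atom supports form an open basis of a topology on $\ASpec B$.
\end{Def}

\begin{Thm}[{\cite[Proposition 2.2, Theorems 2.9 and 4.3]{Kanda}}]\label{Thm:Kanda}\leavevmode
\begin{enumerate}
\item Every nonzero module has a monoform submodule, and nonzero submodules of monoform modules are monoform.
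\item The assignment $\mcS\mapsto\ASupp\mcS=\bigcup_{M\in\mcS}\ASupp M$ is a bijection from the Serre subcategories of $\fgmod B$ to the open subsets of $\ASpec B$. Its inverse sends $\Phi$ to the category of modules with atom support in $\Phi$.
\end{enumerate}
\end{Thm}

If $H$ is monoform, it follows from the definitions that $\ASupp H\setminus\{\overline H\}$ is the union of the atom supports of the proper quotients of $H$.

\begin{Def}
Let $\mcS$ be a Serre subcategory of $\fgmod B$. Set $\Phi_{-1}=\ASupp\mcS$, and define open subsets inductively by
\[
\Phi_j=\{\alpha\in\ASpec B\mid\Phi_{j-1}\cup\{\alpha\}\text{ is open}\}\qquad(j\geq0).
\]
Let $\mcS_j$ be the Serre subcategory corresponding to $\Phi_j$, so that $\mcS=\mcS_{-1}\subset\mcS_0\subset\cdots$.
\end{Def}

\begin{Lem}\label{Lem:isolated}
Let $H$ be monoform and $j\geq0$. Then $\overline H\in\Phi_j$ if and only if $H$ has a nonzero submodule $H'$ whose proper quotients all belong to $\mcS_{j-1}$.
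\end{Lem}

\begin{proof}
Suppose that $\Phi_{j-1}\cup\{\overline H\}$ is open. Then it contains the atom support of some monoform module equivalent to $H$, and hence that of some nonzero submodule $H'$ of $H$. The proper quotients of $H'$ have atom support in $\Phi_{j-1}$. Conversely, if $H'$ is as in the statement, then $\Phi_{j-1}\cup\{\overline H\}=\Phi_{j-1}\cup\ASupp H'$ is open.
\end{proof}

The next proposition identifies the $\mcS_j$ with the classical filtration by Krull dimension relative to $\mcS$.

\begin{Prop}\label{Prop:chain}
Let $j\geq0$. A module $M$ belongs to $\mcS_j$ if and only if, for every chain $M\supset M_1\supset M_2\supset\cdots$, all but finitely many $M_i/M_{i+1}$ belong to $\mcS_{j-1}$. In particular, $\Kdim M\leq j$ implies $M\in\mcS_j$.
\end{Prop}

\begin{proof}
The modules satisfying the chain condition form a Serre subcategory $\mathcal D$. By Theorem \ref{Thm:Kanda}, it suffices to show that $\ASupp\mathcal D=\Phi_j$. If $\overline H\in\Phi_j$, then the module $H'$ of Lemma \ref{Lem:isolated} belongs to $\mathcal D$.

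Conversely, let $H\in\mathcal D$ be monoform. If every nonzero submodule of $H$ had a proper quotient outside $\mcS_{j-1}$, we could construct an infinite descending chain with no factor in $\mcS_{j-1}$. Hence $\overline H\in\Phi_j$ by Lemma \ref{Lem:isolated}. The last assertion follows by induction on $j$.
\end{proof}

We now show that a general specialization lowers the index $j$.

\begin{Prop}\label{Prop:cut}
Let $t$ be a central element of $B$, and let $M\in\mcS_j$ with $j\geq0$. Then $M/M(t-\lambda)\in\mcS_{j-1}$ for all but finitely many $\lambda\in k$.
\end{Prop}

\begin{proof}
By Theorem \ref{Thm:Kanda} and Lemma \ref{Lem:isolated}, every nonzero quotient of $M$ has a monoform submodule whose proper quotients belong to $\mcS_{j-1}$. Since $M$ is noetherian, it has a finite filtration whose factors $H_i$ are modules of this kind. For each $i$, there is at most one $\lambda$ with $H_i(t-\lambda)=0$. If $\lambda$ avoids these values, then every $H_i/H_i(t-\lambda)$ belongs to $\mcS_{j-1}$. The module $M/M(t-\lambda)$ is an iterated extension of quotients of these modules.
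\end{proof}

In the rest of this section, let $B=R[t_1,\ldots,t_p]$ with $R$ right noetherian. Let $\mfb$ be an ideal of $R$, and let $\mcS=\mcS(\mfb)$ consist of the modules annihilated by a power of $\mfb$. Give the variables nonnegative integer weights, and let $L\in\fgmod R$. For $x\in L[t]$, write $x_w$ for its component of weight $w$. A submodule $N$ of $L[t]$ has the \emph{initial submodule}
\[
\ini N=\bigoplus_{w\geq0}\{x_w\mid x\in N,\ x_{w'}=0\text{ for all }w'>w\}.
\]

\begin{Prop}\label{Prop:initial}
Let $N\subset N'$ be submodules of $L[t]$ and $j\geq-1$. If $\ini N'/\ini N\in\mcS_j$, then $N'/N\in\mcS_j$.
\end{Prop}

\begin{proof}
Let $j=-1$, and suppose that $(\ini N')\mfb^e\subset\ini N$. If $x\in N'$ has weight at most $w$ and $b\in\mfb^e$, then $xb$ is congruent modulo $N$ to an element of $N'$ of weight less than $w$. Thus $x\mfb^{e(w+1)}\subset N$. Since $N'$ is finitely generated, $N'/N\in\mcS$.

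For $j\geq0$, apply $\ini$ to a descending chain between $N'$ and $N$, and use Proposition \ref{Prop:chain} and induction on $j$.
\end{proof}

\section{Families of homomorphisms over prime rings}
\label{sec:prime}

In this section, $R$ is a prime right noetherian $k$-algebra. Its right quotient ring $D$ is a matrix ring over a division ring $\Delta$. Let $Z$ be the center of $\Delta$, and set $\delta=(\dim_Z\Delta)^{1/2}$. For a finitely generated module $X$, write $X_D=X\otimes_RD$, and let $\ell(X)$ be the length of $X_D$. Thus $X$ is torsion if and only if $\ell(X)=0$. Recall that every nonzero ideal of $R$ contains a regular element.

Fix $n\geq1$ and variables $\mu=(\mu_1,\ldots,\mu_n)$. We write $X[\mu]_q$ for the part of $X[\mu]$ of degree $q$. The following lemma is standard.

\begin{Lem}\label{Lem:embed}
Let $J\subset R^m$ be a submodule, and let $Y$ be a finitely generated torsionfree module with $\ell(Y)\geq\ell(J)$. Then some homomorphism $R^m\to Y$ is injective on $J$.
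\end{Lem}

\begin{proof}
Choose $A\colon R^m\to Y$ such that $\ell(A(J))$ is maximal. Suppose that $x\in J\cap\Ker A$ has a nonzero coordinate $x_i$. Then $\ell(A(J))<\ell(Y)$, so $Y$ has a nonzero submodule $Y'$ with $Y'\cap A(J)=0$. Since $Y'$ is torsionfree, it is faithful, and $wx_i\neq0$ for some $w\in Y'$. Define $A'(z)=wz_i$. The kernel of $A+A'$ on $J$ is $J\cap\Ker A\cap\Ker A'$, which has smaller $\ell$ than $J\cap\Ker A$. This contradicts the choice of $A$.
\end{proof}

Let $\Delta_Z\langle X\rangle$ be the ring freely generated over $\Delta$ by a set $X$ of noncommuting variables which centralize $Z$. A square matrix of size $h$ is \emph{full} if it is not the product of an $h\times(h-1)$ matrix and an $(h-1)\times h$ matrix.

\begin{Thm}[{Cohn's specialization lemma \cite[Section 6.2]{Cohn}}]\label{Thm:Cohn}
Let $\Delta$ be a division ring which is infinite-dimensional over its infinite center $Z$. Then every full matrix over $\Delta_Z\langle X\rangle$ becomes invertible for some values of the variables in $\Delta$.
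\end{Thm}

\begin{Lem}\label{Lem:generic}
Let $X$ and $Y$ be $D$-modules of finite lengths $u+\sigma$ and $u$, where $\sigma\geq1$ and $\sigma\delta\geq n-1$. Then there exist $\varphi_1,\ldots,\varphi_n\in\Hom_D(X,Y)$ such that
\[
\textstyle\sum_l\mu_l\varphi_l\colon X[\mu]_q\to Y[\mu]_{q+1}
\]
is surjective for all large $q$.
\end{Lem}

\begin{proof}
Surjectivity for one $q$ implies it for all larger $q$. We may assume that $D=\Delta$, $X=\Delta^{u+\sigma}$, and $Y=\Delta^u$ with $u\geq1$.

First consider a field $K$ and an integer $\sigma'\geq n-1$. Take the $u'\times(u'+\sigma')$ matrix over $K[\mu]$ with $\mu_l$ in the positions $(i,i+l-1)$ and zeros elsewhere. It has rank $u'$ at every nonzero point of $\overline K^n$. Hence the map it defines is surjective in large degrees. We call it the band matrix.

Suppose that $\delta$ is finite, and let $K$ be a splitting field of $\Delta$. Then $\Hom_\Delta(X,Y)\otimes_ZK$ is the space of $u\delta\times(u+\sigma)\delta$ matrices over $K$. For fixed $q$, surjectivity is a Zariski open condition on the finite-dimensional $Z$-space $\Hom_\Delta(X,Y)^n$. For large $q$, the band matrix is a $K$-point of this open set. Since $Z$ is infinite, the set has a $Z$-point.

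Suppose that $\delta$ is infinite. Let the entries of the matrices $\varphi_l$ be distinct noncommuting variables, and let $A_q$ be the matrix of the resulting map in degree $q$. If we substitute $n\times n$ matrices over $Z$ for the variables, then the $\varphi_l$ become arbitrary $un\times(u+\sigma)n$ matrices. By the band matrix, there are $q$ and a substitution which makes $A_q$ right invertible. Let $A'$ be a matrix of new variables such that $A_qA'$ is square. Then $A_qA'$ becomes invertible under a homomorphism to $M_n(\Delta)$, so it is full. By Theorem \ref{Thm:Cohn}, there are values in $\Delta$ for which $A_q$ is right invertible.
\end{proof}

For the rest of this section, fix a nonzero ideal $\mfa$ of $R$, a cyclic module $L=cR$, and a submodule $J$ of the module $R^m$ of columns. Assume that
\begin{equation}\label{eq:slack}
\sigma=\ell(J)-\ell(L)\geq1\quad\text{and}\quad\sigma\delta\geq n-1.
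\end{equation}
A row $y$ of length $m$ with entries in $\mfa$ defines a homomorphism $G_y\colon J\to L$ by $G_y(x)=c\sum_iy_ix_i$. We write $y\in\mfa^{\oplus m}$, and we use the notation $G_y$ also when $x$ and $y$ have polynomial entries.

\begin{Prop}\label{Prop:linear}
There exist rows $y^{(1)},\ldots,y^{(n)}\in\mfa^{\oplus m}$ and $q\geq1$ such that $F=\sum_l\mu_lG_{y^{(l)}}\colon J[\mu]\to L[\mu]$ has the following properties.
\begin{enumerate}
\item $T=L[\mu]_q/F(J[\mu]_{q-1})$ is a torsion module.
\item Let $K=J[\mu]_q\cap\Ker F$, and let $K'\subset K$ be a submodule with $K/K'$ torsion. Then there is a nonzero ideal $\mfb$ of $R$ such that
\[
(L\mfb)[\mu]_q\subset\sum_{y\in\mfa^{\oplus m}}G_y(K').
\]
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Choose $\varphi_l\colon J_D\to L_D$ as in Lemma \ref{Lem:generic}. Since $J_D$ is a direct summand of $D^m$ and $L_D$ is generated by $c$, there are rows $d_l$ over $D$ with $\varphi_l(x)=cd_lx$. Choose a regular element $s$ of $R$ such that all the rows $d_ls$ have entries in $\mfa$. By Lemma \ref{Lem:embed}, there is a matrix $A\colon R^m\to R^m\cap s^{-1}J_D$ which is injective on $J$. Then $sA$ induces an automorphism of $J_D$. Set $y^{(l)}=d_lsA$. On $J_D$, we have $G_{y^{(l)}}=\varphi_l\circ sA$. Hence (1) holds for all large $q$.

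(2) Let $\mathcal K$ be the kernel of $F\colon J_D[\mu]\to L_D[\mu]$. The coordinates of its elements generate a graded ideal of $D[\mu]$. Since $D$ is central simple over $Z$, this ideal is $D\otimes_Z\mft$ for a graded ideal $\mft$ of $Z[\mu]$. Then $\mathcal K\subset J_D\otimes_Z\mft$.

The map $F$ is surjective in large degrees, and $\mft$ is finitely generated. Hence, for large $q$, the map $F$ sends $J_D\otimes_Z\mft_q$ onto $L_D\otimes_Z\mft_{q+1}$, and it induces an isomorphism
\[
J_D\otimes_Z(Z[\mu]/\mft)_q\cong L_D\otimes_Z(Z[\mu]/\mft)_{q+1}.
\]
The Hilbert polynomial $\chi$ of $Z[\mu]/\mft$ thus satisfies $\ell(J)\chi(q)=\ell(L)\chi(q+1)$. Since $\ell(J)>\ell(L)$, we have $\chi=0$. Fix $q$ so large that (1) holds and $\mft_q=Z[\mu]_q$. The coordinates of the elements of $\mathcal K_q=K'D$ then generate $D[\mu]_q$ as a $D$-bimodule.

Let $W\subset R[\mu]_q$ be the additive group generated by the elements $y\kappa$ with $y\in\mfa^{\oplus m}$ and $\kappa\in K'$. It is an $R$-subbimodule. Left multiplication by a regular element of $R$ is an injective endomorphism of $WD$, and is bijective because $WD$ has finite length. Thus $WD$ is a $D$-subbimodule of $D[\mu]_q$. As $\mfa$ contains a regular element, $WD$ contains the coordinates of the elements of $K'D$. Therefore $WD=D[\mu]_q$.

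It follows that there is a regular element $r\in R$ whose product with each monomial of degree $q$ lies in $W$. Set $\mfb=RrR$. Then $\sum_yG_y(K')=cW\supset(L\mfb)[\mu]_q$.
\end{proof}

We remove the torsion module $T$ by adding terms of lower weight in new variables $\nu=(\nu_1,\ldots,\nu_n)$. It is important that the conclusion is not affected by further perturbations.

\begin{Prop}\label{Prop:block}
There exist a row $y$ with entries in $\mfa[\mu,\nu]$, a nonzero ideal $\mfb$ of $R$, and integers $q,h\geq1$ with the following property.

Let $\tau$ be any finite set of further variables, and let $U\colon J[\tau]\to L[\tau]$ be any $R[\tau]$-homomorphism. Set $t=(\mu,\nu,\tau)$ and $f=G_y+U\colon J[t]\to L[t]$. Give the variables in $\mu$, $\nu$, and $\tau$ the weights $2h$, $1$, and $0$, respectively. Then $L[t]/\ini f(J[t])$ is annihilated by
\[
\mfb\cdot(\mu_1,\ldots,\mu_n)^q\cdot(\nu_1^h,\ldots,\nu_n^h).
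\]
\end{Prop}

\begin{proof}
Take $F$, $q$, $T$, and $K$ from Proposition \ref{Prop:linear}. We construct rows $z_1,z_2,\ldots\in\mfa^{\oplus m}$ and labels $i(1),i(2),\ldots\in\{1,\ldots,n\}$. Write $G_s=G_{z_s}$ and
\[
K_s=\{\kappa\in K\mid G_j(\kappa)\in F(J[\mu]_{q-1})\text{ for all }j<s\}.
\]
The module $K/K_s$ embeds in $T^{s-1}$, so it is torsion.

We treat the labels $i=1,\ldots,n$ in turn. Suppose that $z_1,\ldots,z_{s-1}$ have been chosen. Let $T_i$ be the image in $T$ of the sum of the $G_j(K_j)$ with $j<s$ and $i(j)=i$. If the image of $G_z(K_s)$ is not contained in $T_i$ for some row $z\in\mfa^{\oplus m}$, set $z_s=z$ and $i(s)=i$, and repeat. Since $T$ is noetherian, this stops. At that point, Proposition \ref{Prop:linear} (2) gives a nonzero ideal $\mfb_i$ with $T\mfb_i\subset T_i$, and we pass to the next label.

Let $h$ be the total number of rows chosen; by adding a zero row, we may assume that $h\geq1$. The ideal $\mfb=\bigcap_i\mfb_i$ is nonzero, and for each $i$ we have
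\begin{equation}\label{eq:cover}
(L\mfb)[\mu]_q\subset F(J[\mu]_{q-1})+\sum_{i(s)=i}G_s(K_s).
\end{equation}
Set $\omega_s=\nu_{i(s)}^{h+1-s}$ and $y=\sum_l\mu_ly^{(l)}+\sum_s\omega_sz_s$. Then
\[
f=F+\sum_{s=1}^h\omega_sG_s+U,
\]
and the summands have the strictly decreasing weights $2h,h,h-1,\ldots,1,0$.

Let $N=f(J[t])$. Clearly $F(J[\mu])\subset\ini N$. Let $\kappa\in K_s$. For $j<s$, choose $x_j\in J[\mu]_{q-1}$ with $G_j(\kappa)=F(x_j)$. Since $F(\kappa)=0$,
\[
f\Big(\kappa-\sum_{j<s}\omega_jx_j\Big)=\sum_{j\geq s}\omega_jG_j(\kappa)+U(\kappa)-\sum_{j<s}\omega_j(f-F)(x_j).
\]
The term $U(\kappa)$ has weight $2hq$, and the last sum has weight at most $h+h+2h(q-1)=2hq$. The $j$-th term of the first sum has weight $2hq+h+1-j$. Hence $\omega_sG_s(\kappa)\in\ini N$. Together with \eqref{eq:cover}, this gives $\nu_i^h(L\mfb)[\mu]_q\subset\ini N$ for every $i$.
\end{proof}

\section{Proof of Main Theorem 2}

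We cover the prime spectrum by finitely many locally closed subsets, use a separate set of variables for each of them, and then specialize all the variables.

\begin{Thm}\label{Thm:stable}
Let $R$ be a right noetherian $k$-algebra with $\Kdim R\leq d<\infty$, and let $\mfa$ be an ideal. Let $M$ be generated by $a_1,\ldots,a_m,c$, and assume that $M=\sum_ia_iR+M\mfa$. Assume that $m>\rho_\mfp(M)$ and $(m-\rho_\mfp(M))\deg\mfp\geq d$ for every prime ideal $\mfp\not\supset\mfa$. Then $M=\sum_i(a_i+cy_i)R$ for some $y_1,\ldots,y_m\in\mfa$.
\end{Thm}

\begin{proof}
Set $n=d+1$. For a prime ideal $\mfp\not\supset\mfa$, let $L_\mfp$ be the submodule of $M/M\mfp$ generated by the image of $c$, and set
\[
J_\mfp=\Big\{x\in(R/\mfp)^m\ \Big|\ \sum_ia_ix_i\in L_\mfp\Big\}.
\]
Then $(R/\mfp)^m/J_\mfp\cong(M/M\mfp)/L_\mfp$. In the notation of Section \ref{sec:prime} for the ring $R/\mfp$, we obtain
\[
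\ell(J_\mfp)-\ell(L_\mfp)=(m-\rho_\mfp(M))\,\ell(R/\mfp),\qquad\deg\mfp=\ell(R/\mfp)\,\delta.
\]
Thus \eqref{eq:slack} holds. Apply Proposition \ref{Prop:block} with the nonzero ideal $(\mfa+\mfp)/\mfp$, and lift the result to $R$. This gives an ideal $\mfb_\mfp\supsetneq\mfp$ and a row $y_\mfp$ of polynomials in $2n$ variables with coefficients in $\mfa$. Set
\[
\Sigma_\mfp=\{\mfq\text{ prime}\mid\mfp\subset\mfq,\ \mfb_\mfp\not\subset\mfq\}.
\]

We claim that finitely many $\Sigma_\mfp$ cover the primes not containing $\mfa$. Otherwise, choose an ideal $\mfc$ maximal with the property that the primes containing $\mfc$ and not $\mfa$ have no such finite cover. Then $\mfc\not\supset\mfa$, and $\mfc$ is prime, because there are only finitely many primes minimal over it. Every prime containing $\mfc$ either lies in $\Sigma_\mfc$ or contains $\mfb_\mfc$. This contradicts the maximality of $\mfc$.

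Let $\Pi$ be the finite set of primes in such a cover. Use disjoint sets of variables for the rows $y_\mfp$ with $\mfp\in\Pi$, and let $t=(t_1,\ldots,t_p)$ be the list of all these variables. Set
\[
y(t)=\sum_{\mfp\in\Pi}y_\mfp,\qquad C=M[t]\Big/\sum_i(a_i+cy_i(t))R[t].
\]

Fix $\mfp\in\Pi$. The map $f(x)=\sum_i(a_i+cy_i(t))x_i$ sends $J_\mfp[t]$ into $L_\mfp[t]$. Since $a_i\equiv-cy_i(t)$ in $C$, the module $C/C\mfp$ is a quotient of $L_\mfp[t]/f(J_\mfp[t])$. Moreover $f=G_{y_\mfp}+U$, where $U$ does not involve the variables $\mu,\nu$ of $y_\mfp$.

By Proposition \ref{Prop:block}, the module $L_\mfp[t]/\ini f(J_\mfp[t])$ has a finite filtration in which each factor is annihilated by $\mfb_\mfp$, by all the $\mu_l$, or by all the $\nu_l$. A factor of the second or third kind is a finitely generated module over a polynomial ring over $R$ in $p-n$ variables. Its Krull dimension is therefore at most $d+p-n=p-1$. By Propositions \ref{Prop:chain} and \ref{Prop:initial},
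\[
C/C\mfp\in\mcS(\mfb_\mfp)_{p-1}.
\]

Apply Proposition \ref{Prop:cut} to $t_1,\ldots,t_p$ in turn, for all $\mfp\in\Pi$ simultaneously. Each step excludes only finitely many values. We obtain $\lambda\in k^p$ such that the module
\[
C_\lambda=C\Big/\sum_jC(t_j-\lambda_j)=M\Big/\sum_i(a_i+cy_i(\lambda))R
\]
has the following property: $C_\lambda/C_\lambda\mfp$ is annihilated by a power of $\mfb_\mfp$ for every $\mfp\in\Pi$.

Suppose that $C_\lambda$ has a simple quotient $S$, with annihilator $\mfq$. Since $y_i(\lambda)\in\mfa$, we have $C_\lambda=C_\lambda\mfa$, and hence $\mfq\not\supset\mfa$. Thus $\mfq\in\Sigma_\mfp$ for some $\mfp\in\Pi$. Then $S$ is a quotient of $C_\lambda/C_\lambda\mfp$, and so $\mfb_\mfp\subset\mfq$. This is a contradiction, and $C_\lambda=0$.
\end{proof}

\begin{rem}
The numerical condition is sharp. For $R=M_N(\mathbb R[x_1,\ldots,x_d])$ with $d\geq1$ and $M=\mfa=R$, the theorem gives $\sr R\leq1+\lceil d/N\rceil$. Equality holds by Vaserstein \cite{Vaserstein}.
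\end{rem}

\section{In the case of polynomial rings}

For the prime ideals of small degree, we need a version of Suslin's transitivity theorem with coefficients in a semisimple algebra. The arguments of this section are those of Quillen and Suslin (\cite{Quillen76}, \cite{Suslin77}; see also \cite{Suslin78}). We include them to have the precise statement available.

\begin{Lem}\label{Lem:dilation}
Let $s$ be a central regular element of a ring $A$, and let $m\geq3$. If $\varepsilon(z)\in E_m(A[s^{-1}][z])$ and $\varepsilon(0)=1$, then $\varepsilon(s^Nz)\in E_m(A[z])$ for all large $N$.
\end{Lem}

\begin{proof}
Let $\Gamma_N$ be the group generated by the $e_{ij}(s^Nb)$ with $b\in A[z]$. Let $\gamma=e_{uv}(as^{-e})$ with $a\in A$, and let $N\geq2e$. If $(u,v)\neq(j,i)$, then the commutator relations give $\gamma e_{ij}(s^Nb)\gamma^{-1}\in\Gamma_{N-e}$. If $(u,v)=(j,i)$, choose $l\neq i,j$ and write
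\[
e_{ij}(s^Nb)=[e_{il}(s^{\lfloor N/2\rfloor}b),\,e_{lj}(s^{\lceil N/2\rceil})].
\]
Thus $\gamma\Gamma_N\gamma^{-1}\subset\Gamma_{\lfloor N/2\rfloor-e}$. By iteration, every $\gamma\in E_m(A[s^{-1}])$ satisfies $\gamma\Gamma_N\gamma^{-1}\subset E_m(A[z])$ for large $N$.

Since $\varepsilon(0)=1$, the matrix $\varepsilon(z)$ is a product of matrices $\gamma e_{ij}(zb(z))\gamma^{-1}$ with $\gamma\in E_m(A[s^{-1}])$ and $b(z)\in A[s^{-1}][z]$. Substituting $s^Nz$ for $z$ proves the lemma.
\end{proof}

\begin{Prop}\label{Prop:Suslin}
Let $\Lambda$ be a finite-dimensional semisimple $k$-algebra and $m\geq3$. Then every unimodular row of length $m$ over $\Lambda[x_1,\ldots,x_r]$ belongs to $e_1E_m(\Lambda[x_1,\ldots,x_r])$.
\end{Prop}

\begin{proof}
First let $\Lambda$ be a division algebra. We use induction on $r$, the case $r=0$ being clear. Set $O=k[x_1,\ldots,x_{r-1}]$, $A=\Lambda\otimes_kO$, and $x=x_r$. Let $v=v(x)$ be a unimodular row over $A[x]$. After an elementary transformation and a $k$-linear change of variables, we may assume that the leading coefficient of $v_1\in A[x]$ is a unit.

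Let $\mfm$ be a maximal ideal of $O$. Then $Y=A_\mfm[x]/v_1A_\mfm[x]$ is finitely generated over $O_\mfm$, and $A_\mfm[x]$ acts on $Y/Y\mfm$ through an artinian ring. In an artinian ring, if $a$ and a right ideal $I$ generate the unit right ideal, then $a+I$ contains a unit (\cite{Bass}). Hence some element $v_2'=v_2+\sum_{i\geq3}v_iy_i$ generates $Y/Y\mfm$. By Nakayama's lemma, $(v_1,v_2')$ is unimodular over $A_\mfm[x]$. Since $m\geq3$, we obtain $v(x)=e_1\eta(x)$ with $\eta(x)\in E_m(A[s^{-1}][x])$ for some $s\in O\setminus\mfm$.

Now consider the set
\[
\mfq=\{o\in O\mid v(x+oz)\in v(x)E_m(A[x,z])\}.
\]
The substitutions $x\mapsto x+o'z$ and $z\mapsto o'z$ show that $\mfq$ is an ideal of $O$. Apply Lemma \ref{Lem:dilation} over $A[x]$ to $\varepsilon(z)=\eta(x)^{-1}\eta(x+z)$. It shows that a power of $s$ lies in $\mfq$. Thus $\mfq$ is contained in no maximal ideal, and $1\in\mfq$. Setting $z=-x$, we get $v(0)\in v(x)E_m(A[x])$, and the induction hypothesis applies to $v(0)$.

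In general, we may assume that $\Lambda=M_N(\Delta)$ for a division algebra $\Delta$. Set $S=\Delta[x_1,\ldots,x_r]$. Then $E_m(M_N(S))=E_{mN}(S)$, and a unimodular row over $M_N(S)$ is a right invertible $N\times mN$ matrix over $S$. Since $mN\geq N+2$, the first part applies to its rows one after another. Elementary column operations thus reduce it to $(1_N\ 0)$.
\end{proof}

\section{In the case of enveloping algebras}

In this section, $k$ has characteristic zero, and $\mfg$ is a Lie algebra over $k$ of finite dimension $d$. The algebra $R=U(\mfg)$ is a noetherian domain with $\Kdim R\leq d$, since its associated graded ring is a polynomial ring in $d$ variables. Set $r=\dim\mfg/[\mfg,\mfg]$.

\begin{Prop}\label{Prop:small}
There exist an ideal $\mfa$ of $R$ and a finite-dimensional semisimple $k$-algebra $\Lambda$ such that $R/\mfa\cong\Lambda[x_1,\ldots,x_r]$, and $\deg\mfp\geq d$ for every prime ideal $\mfp\not\supset\mfa$.
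\end{Prop}

\begin{proof}
Let $\mfn=[\mfg,\operatorname{rad}\mfg]$. We use the following standard facts (\cite[Chapter I, \S\S5--6]{Bourbaki}). The formation of $\mfn$ commutes with field extensions, and $\mfn$ acts as zero on every finite-dimensional irreducible representation. Moreover $\mfg/\mfn$ is the product of a semisimple Lie algebra $\mfs$ and an abelian Lie algebra of dimension $r$. Hence $U(\mfg/\mfn)=U(\mfs)[x_1,\ldots,x_r]$.

Up to isomorphism, $\mfs\otimes\overline k$ has only finitely many irreducible representations of dimension at most $d$. Let $\Lambda$ be the quotient of $U(\mfs)$ by the intersection of their annihilators. It is finite-dimensional, and it is semisimple by Weyl's theorem. Let $\mfa$ be the kernel of the surjection $R\to\Lambda[x_1,\ldots,x_r]$.

Let $\mfp$ be a prime ideal with $e=\deg\mfp<d$, and let $Z$ be the center of $Q_\mfp$. The $Z$-span of $R/\mfp$ is a finite-dimensional subalgebra of $Q_\mfp$. It contains the inverses of the regular elements of $R/\mfp$, so it equals $Q_\mfp$. The embedding
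\[
R/\mfp\hookrightarrow Q_\mfp\otimes_Z\overline Z\cong M_e(\overline Z)
\]
therefore gives an irreducible representation of $\mfg\otimes\overline Z$. On it, $\mfn$ acts as zero and the $x_i$ act as scalars. Thus it is irreducible over $\mfs\otimes\overline Z$. By highest weight theory, it is extended from an irreducible representation of $\mfs\otimes\overline k$. Hence $\mfa\subset\mfp$.
\end{proof}

We can now prove Main Theorem 1.

\begin{Thm}\label{Thm:enveloping}
Let $R=U(\mfg)$ be as above.
\begin{enumerate}
\item Every finitely generated projective $R$-module of rank at least two is free.
\item For $m\geq3$, every unimodular row of length $m$ belongs to $e_1E_m(R)$.
\item $\sr R\leq\max\{2,r+1\}$.
\end{enumerate}
\end{Thm}

\begin{proof}
Take $\mfa$ as in Proposition \ref{Prop:small}. Since $\rho_\mfp(R)=1$ for all $\mfp$, Theorem \ref{Thm:stable} gives the following statement.
\begin{itemize}
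\item[$(*)$] Let $(a_1,\ldots,a_l,c)$ be unimodular with $l\geq2$, and let $(a_1,\ldots,a_l)$ be unimodular modulo $\mfa$. Then $(a_1+cy_1,\ldots,a_l+cy_l)$ is unimodular for some $y_i\in R$.
\end{itemize}

(2) Let $v$ be unimodular of length $m\geq3$. Elementary matrices over $R/\mfa$ lift to $R$. By Proposition \ref{Prop:Suslin}, we may therefore assume that $v\equiv e_1$ modulo $\mfa$. By $(*)$, elementary transformations make the first $m-1$ entries unimodular. Hence $v\in e_1E_m(R)$.

(1) Let $P$ be finitely generated projective of rank at least two. By \cite{Quillen73} (see also \cite[Chapter 12]{MR}), the module $P\oplus R^s$ is free for some $s\geq0$. Choose $s$ minimal, and suppose that $s\geq1$. Then $P\oplus R^{s-1}$ is the kernel of a surjection $R^m\to R$ with $m\geq3$. This surjection is given by a unimodular row. By (2), its kernel is isomorphic to that of $e_1$, which is free. This contradicts the minimality of $s$.

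(3) Let $l=\max\{2,r+1\}$. The ring $R/\mfa$ has Krull dimension at most $r$. Theorem \ref{Thm:stable}, applied to this ring and its unit ideal, gives $\sr(R/\mfa)\leq l$. Given a unimodular row $(a_1,\ldots,a_l,c)$ over $R$, we can thus add right multiples of $c$ to the $a_i$ to make $(a_1,\ldots,a_l)$ unimodular modulo $\mfa$. Now apply $(*)$.
\end{proof}

\begin{Cor}
If $\mfg$ is a nonzero semisimple Lie algebra, or more generally if $\mfg\neq0$ and $r\leq1$, then $\sr U(\mfg)=2$.
\end{Cor}

\begin{proof}
Let $0\neq x\in\mfg$. The row $(x,1-x^2)$ is unimodular. For every $y$, the element $x+(1-x^2)y$ has positive degree, so it is not right invertible. Hence $\sr U(\mfg)\geq2$.
\end{proof}

\section{In the case of simple noetherian rings}

In this section, $R$ is a simple, left and right noetherian ring of finite global dimension, and its center $k$ is infinite. The Krull dimension of $R$ is not assumed to be finite. We measure the effect of a specialization by $\Ext$ groups instead.

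\begin{Prop}\label{Prop:torsion}
Let $M$ be a finitely generated torsion module and $I$ a nonzero right ideal. Then $M=aI$ for some $a\in M$.
\end{Prop}

\begin{proof}
Let $n$ be larger than the global dimension. For any $a_1,\ldots,a_{s-1}\in M$, the right ideal
\[
I_s=\{x\in I\mid a_jx=0\text{ for all }j<s\}
\]
is nonzero, since $M$ is torsion. As $R$ is simple, $MI_s=M$. By the procedure in the proof of Proposition \ref{Prop:block}, we obtain $a_1,\ldots,a_h\in M$ and labels $i(s)\in\{1,\ldots,n\}$ such that $\sum_{i(s)=i}a_sI_s=M$ for each $i$. Set
\[
a(\nu)=\sum_s\nu_{i(s)}^{h+1-s}a_s,\qquad C_0=M[\nu]/a(\nu)I[\nu].
\]
With respect to total degree, the initial submodule of $a(\nu)I[\nu]$ contains $\nu_i^hM$ for every $i$. Hence $C_0$ is finitely generated over $R$.

We choose $\lambda_1,\ldots,\lambda_n\in k$ inductively such that $C_j=C_{j-1}/C_{j-1}(\nu_j-\lambda_j)$ satisfies $\Ext^i_R(C_j,R)=0$ for $i<j$. An endomorphism of a noetherian module has only finitely many eigenvalues in $k$, since its eigenspaces are independent submodules. We can therefore choose $\lambda_j$ such that $\nu_j-\lambda_j$ acts injectively both on $C_{j-1}$ and on the noetherian left module $\Ext^{j-1}_R(C_{j-1},R)$. The long exact sequence gives the required vanishing.

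A nonzero finitely generated module $C$ of projective dimension $e<\infty$ has $\Ext^e_R(C,R)\neq0$. Therefore $M/a(\lambda)I=C_n=0$.
\end{proof}

\begin{Thm}\label{Thm:simple}
Every simple, left and right noetherian ring of finite global dimension with infinite center is Morita equivalent to a domain.
\end{Thm}

\begin{proof}
Let $V$ be a uniform right ideal of $R$. The even and odd terms of a finite projective resolution of $V$ give finitely generated projective modules $P_0$ and $P_1$ with $\ell(P_0)=\ell(P_1)+1$. We construct a surjection $P_0\to P_1$.

Choose a nonzero homomorphism $\pi\colon P_0\to V$. Then $\ell(\Ker\pi)=\ell(P_1)$. By Lemma \ref{Lem:embed}, there is $f\colon P_0\to P_1$ which is injective on $\Ker\pi$. The module $M=P_1/f(\Ker\pi)$ is torsion, so the kernel $I$ of the induced map $\pi(P_0)\to M$ is a nonzero right ideal. By Proposition \ref{Prop:torsion}, there is $b\in P_1$ whose image $a\in M$ satisfies $aI=M$.

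Define $g(x)=f(x)+b\pi(x)$. Then $g(\Ker\pi)=f(\Ker\pi)$, and $g(\pi^{-1}(I))$ maps onto $M$. Hence $g$ is surjective.

The kernel $H$ of $g$ is projective with $\ell(H)=1$. It is a progenerator because $R$ is simple. It is monoform, because it is torsionfree and its proper quotients are torsion. Its nonzero endomorphisms are therefore injective, and $\operatorname{End}_R(H)$ is a domain.
\end{proof}

\end{document}
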